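\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\dd}{\,\mathrm{d}}

\begin{document}

\title{Energy-Supercritical Equivariant Wave Maps With Gibbs Data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider equivariant wave maps into the sphere in space dimension $d\geq3$. This equation is energy-supercritical: smooth solutions can blow up, and weak solutions need not be unique. We prove that almost every datum for the Gibbs measure has exactly one global solution, and that the resulting flow preserves the measure. This holds at every temperature, on a ball and on $\R^d$. The earlier result for this equation required the removal of a neighborhood of the origin. The proof combines nonlinear smoothing, obtained from bounds for Bessel functions, with an averaging effect of the random linear wave.
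\end{abstract}

\maketitle

\section{Introduction}

Bringmann \cite{Br22} constructed invariant Gibbs measures for the equivariant wave maps equation
\begin{equation}\label{wm}
\partial_t^2\psi-\Delta\psi+\frac{\kappa\sin(2\psi)}{2|x|^2}=0
\end{equation}
in the exterior of the unit ball of $\R^3$. Here $\psi$ is real and radial, and $\kappa>0$. When $\kappa=d-1$, this is the condition for $(\frac{x}{|x|}\sin\psi,\cos\psi)$ to be a wave map from $\R^{1+d}$ to $\mathbb{S}^d$. The other equivariance classes have $\kappa=k(k+d-2)$.

The obstacle makes the nonlinearity globally Lipschitz, and it breaks the scaling $\psi(t,x)\mapsto\psi(\lambda t,\lambda x)$. Without it, the energy
\[
E=\frac12\int\Big(|\partial_t\psi|^2+|\partial_r\psi|^2+\frac{\kappa\sin^2\psi}{r^2}\Big)r^{d-1}\dd r
\]
is supercritical for $d\geq3$. Our aim is to treat this case. For all $d\geq3$, $\kappa>0$ and $\theta>0$, we show that \eqref{wm} is almost surely globally well-posed with respect to the Gibbs measure $e^{-E/\theta}$, and that this measure is invariant. We do so first on a ball, and then on $\R^d$.

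\subsection{Supercritical waves and random data}

The deterministic theory of \eqref{wm} fails in two ways. Shatah \cite{Sh88} found self-similar blowup from smooth data, and this blowup is stable \cite{Do11}, \cite{CDX16}. Moreover, data of finite energy may have several weak solutions \cite{SS98}; we recall an example in Appendix \ref{app}.

The use of Gibbs measures for dispersive equations goes back to Lebowitz-Rose-Speer \cite{LRS88} and Bourgain \cite{Bo94}, \cite{Bo96}. For radial waves with a power nonlinearity, invariant Gibbs dynamics were obtained by Burq-Tzvetkov \cite{BT08} and Bourgain-Bulut \cite{BB14} on the three-dimensional ball, and by Xu \cite{Xu14} on $\R^3$. All the powers there are energy-subcritical. Oh-Tolomeo-Tzvetkov-Wang \cite{OTTW26} have recently constructed radial $\Phi^4_d$ measures in critical and supercritical dimensions; their theorems concern the measures and not a flow. For wave maps with Brownian data in one space dimension, see \cite{BLS24} and \cite{Br23}. We know of no earlier construction of a unique Gibbs flow for an energy-supercritical wave equation on a domain which contains the center of the scaling.

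We follow the scheme that Deng \cite{De12} used for the radial Schr\"odinger equation with harmonic potential. One looks for the solution in an affine space, the random linear wave plus a smoother remainder. One estimates the interaction of the two by pointwise bounds for the radial eigenfunctions and by Gaussian large deviations. Finite dimensional approximations give the invariance, and the result is finally carried over to Euclidean space.

For \eqref{wm} the smoothing and the existence of solutions are easy, since the sine is bounded. The difficulty is uniqueness. The difference of two solutions satisfies a linear equation whose potential is essentially $\kappa r^{-2}\cos2\psi$. Its size is scale invariant, so shortening the time interval gains nothing. We also cannot expand it in powers of $\psi$, as one would in order to use the multilinear estimates of \cite{De12}, because a typical $\psi$ has size $r^{1-d/2}$ near the origin.

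We use this largeness instead. At distance $r$ from the origin, the random linear wave makes a full turn in a time of order $r^{d-1}$. If $d>2$, this is much shorter than the time $r$ in which a wave crosses that region, so the potential averages out. The remainder is too smooth to undo the oscillation. The averaged potential is subcritical, and uniqueness follows from a weighted resolvent estimate of the type introduced by Kato \cite{Ka66}.

That averaging along a rough path can restore uniqueness is an idea of Davie \cite{Da07} and Catellier-Gubinelli \cite{CG16}. Bechtold-Harang-Rana \cite{BHR} applied it to a one-dimensional wave equation with random boundary values. In our problem the roughness is supplied by the Gibbs measure, and it is used against a singularity in $x$.

Our results have the following limits. The argument does not apply to the critical dimension $d=2$. Typical Gibbs data are discontinuous at the origin, so nothing is claimed about the continuation of smooth solutions. As in \cite{Br22}, we interpret the wave maps equation through the scalar equation \eqref{wm}, and we require the latter to hold across $x=0$.

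\subsection{Notation and the notion of solution}\label{not}

Let $B_R$ be the open ball of radius $R$ in $\R^d$, and put $a=\frac{d-1}{2}\geq1$. Radial functions are integrated against $r^{d-1}\dd r$. We identify a radial function $\psi$ on $B_1$ with $u=r^a\psi$. The Dirichlet Laplacian then becomes $\mathbf{H}=-\partial_r^2+a(a-1)r^{-2}$ on $L^2(0,1)$. Its eigenvalues are $\lambda_n^2$, where $\lambda_1<\lambda_2<\cdots$ are the positive zeros of $J_{a-1/2}$, and its normalized eigenfunctions are
\[
e_n(r)=\frac{\sqrt{2r}\,J_{a-1/2}(\lambda_nr)}{|J_{a+1/2}(\lambda_n)|}.
\]
The classical asymptotics of Bessel functions and of their zeros (\cite{Wa44}, Chapters VII and XV) give $\lambda_n=\pi n+c_d+O(n^{-1})$ and
\begin{equation}\label{bessel}
\begin{aligned}
|e_n(r)|&\lesssim(nr)^a&&\text{if }nr\leq1,\\
e_n(r)&=\sqrt2\cos\big(\lambda_nr-\tfrac{\pi a}{2}\big)+O\big((nr)^{-1}\big)&&\text{if }nr\geq1.
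\end{aligned}
\end{equation}
Equation \eqref{wm} on $B_1$, with $\psi=0$ on the boundary, reads
\begin{equation}\label{eq}
\partial_t^2u+\mathbf{H}u+\cN(u)=0,\qquad \cN(u)=\frac{\kappa}{2}r^{a-2}\sin(2r^{-a}u).
\end{equation}
Note that $|\cN(u)|\leq\kappa r^{-1}$ for every $u$.

For a pair $f=\sum_n(x_n,p_n)e_n$ we set
\[
\|f\|_{\cH^\sigma}^2=\sum_n\big(\lambda_n^{2\sigma}x_n^2+\lambda_n^{2\sigma-2}p_n^2\big),
\]
so that $\cH^1$ is the energy space. Let $S(t)$ be the linear wave group, which is isometric on each $\cH^\sigma$, and let $z_f(t,r)$ be the first component of $S(t)f$. We write
\[
\mathbf{D}F(t)=\int_0^tS(t-t')(0,F(t'))\dd t',
\]
and denote the first component by $DF$. If $|F|\lesssim r^{-1}$, each coefficient of $\mathbf{D}F$ is well defined by \eqref{bessel}.

A \emph{solution} with datum $f\in\cH^0$ on an interval $I\ni0$ is any measurable function $u$ on $I\times(0,1)$ such that
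\[
u=z_f-D\cN(u).
\]
No regularity is assumed. We put $\mathbf{u}(t)=S(t)f-\mathbf{D}\cN(u)(t)$. The function $\psi=r^{-a}u$ then satisfies \eqref{wm} in the sense of distributions on $I\times B_1$. On $\R^{1+d}$, or on a cone $\{|t|+|x|<L\}$, a solution is any radial, locally integrable distributional solution of \eqref{wm} with the given Cauchy data.

Implicit constants may depend on $d$, $\kappa$, $\theta$ and the exponents which are fixed along the way. The Fourier transform in time is written $\widehat h(\tau)$, and $\Pi_K$ is the projection on the span of $e_1,\dots,e_K$.

\subsection{Main results and organization}

Let $g_n,h_n$ be independent standard real Gaussians, and let $\mu$ be the law of
\begin{equation}\label{data}
f(\omega)=\sqrt\theta\sum_{n\geq1}\big(\lambda_n^{-1}g_n(\omega),h_n(\omega)\big)e_n.
\end{equation}
Almost surely this series belongs to $\cH^\sigma$ exactly when $\sigma<\frac12$. The Gibbs measure on $B_1$ is
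\begin{equation}\label{gibbs}
\dd\nu=Z^{-1}e^{-\mathcal{V}(f)/\theta}\dd\mu,\qquad
\mathcal{V}(f)=\frac\kappa2\int_0^1\sin^2(\psi_0)\,r^{d-3}\dd r,
\end{equation}
where $r^a\psi_0$ is the first component of $f$. The analogous measures on $B_R$ are called $\mu_R$ and $\nu_R$.

\begin{theorem}\label{main}
Let $d\geq3$, $\kappa>0$ and $\frac{d}{2(d-1)}<s<1$. There is a Borel set $\Sigma\subset\cH^0$, with $\Sigma+\cH^s=\Sigma$ and $\mu(\Sigma)=\nu(\Sigma)=1$ for every $\theta>0$, for which the following holds.

(1) Each $f\in\Sigma$ has a global solution $u$ of \eqref{eq}. On every interval containing $0$ it is the only solution with this datum, and
\[
\mathbf{u}\in S(t)f+\bigcap_{\sigma<1}\mathcal{C}(\R,\cH^\sigma).
\]

(2) The maps $\Phi_tf=\mathbf{u}(t)$ form a group of Borel maps of $\Sigma$. If $f\in\Sigma$ and $\|\phi_1\|_{\cH^s},\|\phi_2\|_{\cH^s}\leq M$, then
\[
\sup_{|t|\leq T}\|\Phi_t(f+\phi_1)-\Phi_t(f+\phi_2)\|_{\cH^{1/2}}\leq C(f,T,M)\|\phi_1-\phi_2\|_{\cH^{1/2}}.
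\]

(3) For every $\theta>0$ and $t\in\R$, the map $\Phi_t$ preserves $\nu$.
\end{theorem}

\begin{theorem}\label{main2}
Let $d\geq3$, $\kappa>0$ and $\theta>0$. There is a probability measure $\nu_\infty$ on radial data on $\R^d$ such that, for each $L$, the law under $\nu_R$ of the restriction to $B_L$ converges in total variation to its law under $\nu_\infty$ as $R\to\infty$.

There is also a set $\Sigma_\infty$ of full $\nu_\infty$ measure, stable under the addition of radial elements of $H^1_{\mathrm{loc}}\times L^2_{\mathrm{loc}}$, such that each datum in $\Sigma_\infty$ has exactly one solution of \eqref{wm} on $\R^{1+d}$. These solutions define a flow on $\Sigma_\infty$ which preserves $\nu_\infty$.
\end{theorem}

The exceptional set in Theorem \ref{main} does not depend on the perturbation in $\cH^s$. Thus almost every sample of \eqref{data}, however small $\theta$ is, restores global well-posedness for all finite energy data at once when it is added to them.

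Section \ref{lin} contains the linear estimates, and Section \ref{gib} constructs $\nu_\infty$. The averaging estimates, on which everything else depends, are in Section \ref{avg}. We prove well-posedness on the ball in Section \ref{wp} and on $\R^d$ in Section \ref{whole}. The invariance statements are proved in Section \ref{inv}. Appendix \ref{app} explains what happens at the origin with and without randomization.

\section{Eigenfunction and resolvent estimates}\label{lin}

\begin{lemma}\label{eig}
We have $\lambda_{n+1}-\lambda_n\gtrsim1$ and $|e_n(r)|\lesssim\min(1,nr)$. There is a constant $C_0$ such that
\begin{equation}\label{lower}
\sum_{K\leq n<2K}e_n(r)^2\geq\frac K2\qquad\text{if }r\leq\tfrac12\text{ and }Kr\geq C_0.
\end{equation}
\end{lemma}

\begin{proof}
The first two claims follow from Section \ref{not}, since the zeros are distinct and $a\geq1$. For the last one, \eqref{bessel} gives $e_n(r)^2=1+\cos(2\pi nr+\gamma)+O((Kr)^{-1})$, with $\gamma$ independent of $n$. The sum of the cosines is bounded by $1/\sin(\pi r)$. So the left side of \eqref{lower} is $K+O(r^{-1})$.
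\end{proof}

Let $0<\beta<\frac12$ and $\Lambda\geq1$. We write $\zeta=\Lambda+\ii\tau$ and $m(\tau,r)=(r^{-1}+|\zeta|)^\beta$. For a function $h$ of time, let $\|h\|_{r,\pm}=\|m(\cdot,r)^{\pm1}\widehat h\|_{L^2}$. For functions of $(t,r)$, let
\[
\|w\|_{\cX}=\sup_{0<r<1}\|e^{-\Lambda t}w(\cdot,r)\|_{r,+},\qquad
\|F\|_{\cY}=\int_0^1\|e^{-\Lambda t}F(\cdot,r)\|_{r,-}\dd r.
\]
Since $m\geq r^{-\beta}$, every $F$ supported in $t\geq0$ satisfies
\begin{equation}\label{triv}
\|F\|_{\cY}\lesssim\int_0^1r^\beta\|F(\cdot,r)\|_{L^2(\R)}\dd r.
\end{equation}
In particular $\|F\|_\cY$ is finite if $|F|\lesssim r^{-1}\one_{[0,T]}(t)$.

\begin{proposition}\label{linear}
Let $\eta\in\mathcal{C}_c^\infty(\R)$ and $0\leq t_1\leq T$, and suppose that $|F|\leq2\kappa r^{-1}\one_{[0,T]}(t)$. Then
\begin{align}
\sup_r\|\eta z_f(\cdot,r)\|_{H^\sigma(\R)}&\lesssim_\eta\|f\|_{\cH^\sigma}\qquad(0\leq\sigma\leq1),\label{l1}\\
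\sup_r\|e^{\pm\Lambda t}\one_{[0,t_1]}z_f(\cdot,r)\|_{r,+}&\lesssim_{T,\Lambda}\|f\|_{\cH^\beta},\label{l2}\\
\|\mathbf{D}F(t_1)\|_{\cH^{1-\beta}}&\lesssim_{T,\Lambda}\|F\|_\cY,\label{l3}\\
\|DF\|_\cX&\lesssim\|F\|_\cY,\label{l4}\\
\sup_r\|\eta DF(\cdot,r)\|_{H^\sigma(\R)}&\lesssim_{\eta,T}1\qquad(0\leq\sigma<1).\label{l5}
\end{align}
The constant in \eqref{l4} does not depend on $\Lambda$ or $T$.
\end{proposition}

\begin{proof}
We estimate the partial sums of the eigenfunction expansions. The same bounds show that, for each $r$, the series for $z_f(\cdot,r)$ and $DF(\cdot,r)$ converge in $L^2_{\mathrm{loc}}(\R)$. This is how these traces are defined.

The $\lambda_n$ are separated and $\widehat\eta$ decays rapidly, so Schur's test gives
\begin{equation}\label{schur}
\Big\|\eta(t)\sum_nc_ne^{\pm\ii\lambda_nt}\Big\|_{H^\sigma}^2\lesssim_\eta\sum_n\lambda_n^{2\sigma}|c_n|^2.
\end{equation}
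With $|e_n|\lesssim1$ this proves \eqref{l1}.

For \eqref{l2} we use $m\lesssim_\Lambda r^{-\beta}+\langle\tau\rangle^\beta$. The first term is handled by \eqref{schur} with $\sigma=0$ and the bound $|e_n(r)|\lesssim(\lambda_nr)^\beta$. The second is handled by \eqref{l1}, because for $\beta<\frac12$ the indicator functions of intervals are uniformly bounded multipliers on $H^\beta(\R)$ \cite{St67}.

The left side of \eqref{l3} is the $\ell^2$ norm of the sequence
\[
\lambda_n^{-\beta}\int_0^{t_1}e^{\ii\lambda_n(t_1-t)}\langle F(t),e_n\rangle\dd t.
\]
Pairing it with a unit vector of $\ell^2$ gives $\iint\one_{[0,t_1]}Fz\dd t\dd r$, where $z$ is a complex linear wave whose datum has $\cH^\beta$ norm $O(1)$. Thus \eqref{l3} follows from \eqref{l2} with the sign $+$.

Next we claim that
\begin{equation}\label{gamma}
\sum_n\frac{e_n(r)^2}{|\lambda_n^2+\zeta^2|}\lesssim m(\tau,r)^{-2}.
\end{equation}
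If $\lambda_n\leq2|\zeta|$, then $|\lambda_n^2+\zeta^2|=|\zeta+\ii\lambda_n||\zeta-\ii\lambda_n|\gtrsim|\zeta|(1+|\lambda_n-|\tau||)$. Otherwise $|\lambda_n^2+\zeta^2|\gtrsim n^2$. By Lemma \ref{eig}, the sum is therefore at most a constant times
\[
\min(1,r|\zeta|)^2\,\frac{\log(2+|\zeta|)}{|\zeta|}+\min(r,|\zeta|^{-1}).
\]
Since $\log(2+|\zeta|)\lesssim|\zeta|^{1-2\beta}$, this is $O(\min(r,|\zeta|^{-1})^{2\beta})$, and \eqref{gamma} is proved.

Let $W$ and $G$ be the Fourier transforms in time of $e^{-\Lambda t}DF$ and $e^{-\Lambda t}F$. Both functions vanish for $t<0$, so $\langle W,e_n\rangle=(\lambda_n^2+\zeta^2)^{-1}\langle G,e_n\rangle$. By \eqref{gamma} and the Cauchy-Schwarz inequality in $n$,
\begin{equation}\label{res}
|W(\tau,r)|\lesssim\int_0^1\frac{|G(\tau,r')|}{m(\tau,r)\,m(\tau,r')}\dd r'.
\end{equation}
Minkowski's inequality now gives \eqref{l4}.

For \eqref{l5} we may assume $\sigma\geq\frac12$. Take $\Lambda=1$ and $\frac\sigma2<\beta<\frac12$. Then $|\zeta|^\sigma m(\tau,r)^{-1}m(\tau,r')^{-1}\leq(r')^{2\beta-\sigma}$. Hence \eqref{res} bounds the $H^\sigma$ norm of $e^{-t}DF(\cdot,r)$ by $CT^{1/2}\int_0^1(r')^{2\beta-\sigma-1}\dd r'$, which is finite.
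\end{proof}

\begin{corollary}[Nonlinear smoothing]\label{smooth}
Let $\sigma<1$. As $F$ ranges over the functions on $[-T,T]\times(0,1)$ with $|F|\leq\kappa r^{-1}$, the functions $\mathbf{D}F$ and $\Pi_K\mathbf{D}F$, $K\geq1$, stay in a compact subset of $\mathcal{C}([-T,T],\cH^\sigma)$. If such functions $F_j$ converge almost everywhere to $F$, then $\mathbf{D}F_j\to\mathbf{D}F$ in this space.
\end{corollary}

\begin{proof}
By time reversal we may consider $t\geq0$. Take $\beta<1-\sigma$, and apply \eqref{l3} and \eqref{triv} to $\one_{[t,t']}F$. This shows that $S(-t)\mathbf{D}F(t)$ is uniformly H\"older continuous with values in $\cH^{1-\beta}$, and it vanishes at $t=0$. The embedding of $\cH^{1-\beta}$ in $\cH^\sigma$ is compact, so the Arzel\`a-Ascoli theorem applies. The last claim follows from \eqref{l3}, \eqref{triv} and dominated convergence.
\end{proof}

\section{Construction of the Gibbs measures}\label{gib}

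The functional $\mathcal{V}$ in \eqref{gibbs} is bounded and continuous on $\cH^0$, because $d\geq3$. So $\nu$ is a probability measure equivalent to $\mu$. The dilation from $B_1$ to $B_R$ preserves \eqref{wm} and multiplies the energy by $R^{d-2}$. It takes the measures $\mu$ and $\nu$ at temperature $\theta R^{2-d}$ to $\mu_R$ and $\nu_R$ at temperature $\theta$.

In the rest of this section we use the variable $\psi$. Under both $\mu_R$ and $\nu_R$ the velocity is a radial white noise independent of the position $\psi_0$, and its restriction to $B_L$ has the same law for all $R>L$. So only $\psi_0$ needs attention. The radial Dirichlet Green's function on $B_R$ is $(\max(r,r')^{2-d}-R^{2-d})/(d-2)$. Under $\mu_R$ we therefore have
\begin{equation}\label{bm}
\psi_0(r)=\sqrt\theta\,\mathbf{B}\Big(\frac{r^{2-d}-R^{2-d}}{d-2}\Big),
\end{equation}
with $\mathbf{B}$ a standard Brownian motion. The density of $\nu_R$ is proportional to
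\begin{equation}\label{cos}
\exp\Big(\frac{\kappa}{4\theta}\int_0^R\cos(2\psi_0(r))\,r^{d-3}\dd r\Big).
\end{equation}

We will use Ginibre's inequality \cite{Gi70}. It was applied to the thermodynamic limit of sine-Gordon measures by Fr\"ohlich-Park \cite{FP78}, and we include the short proof.

\begin{lemma}\label{ginibre}
Let $X$ be a continuous centered Gaussian process, and let $l$ range over the functionals $l(X)=cX(r)$. For a finite positive measure $\rho$ on these functionals, let $\langle\cdot\rangle_\rho$ be the expectation with normalized weight $\exp(\int\cos l(X)\dd\rho(l))$. Then $\langle\cos l_1\rangle_\rho$ is nondecreasing in $\rho$, for each $l_1$.
\end{lemma}

\begin{proof}
By differentiating in $\rho$, it suffices to show that $\cos l_1$ and $\cos l_2$ have nonnegative covariance. Let $X'$ be an independent copy of $X$. Then $Y=\frac12(X+X')$ and $Y'=\frac12(X-X')$ are independent and have the same law. Put $q=\sin l_1\cdot\sin l_2$. By the addition formulas, the covariance is a positive multiple of
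\[
\E\Big[q(Y)q(Y')\exp\Big(2\int\cos l(Y)\cos l(Y')\dd\rho(l)\Big)\Big].
\]
When the exponential is expanded, each term becomes an integral of squares.
\end{proof}

\begin{proposition}\label{limit}
The measure $\nu_\infty$ of Theorem \ref{main2} exists. For $L<R$, the restrictions to $B_L$ of $\nu_\infty$, $\nu_R$ and $\mu_R$ are mutually absolutely continuous.
\end{proposition}

\begin{proof}
Let $L<L'\leq R$. Denote by $Q^{L'}_x$ the law on $(0,L')$ of the Brownian path \eqref{bm} started from $x$ at $r=L'$, weighted by \eqref{cos} with $R$ replaced by $L'$. If $L'<R$, the Markov property shows that $Q_x^{L'}$ is the conditional law under $\nu_R$ given $\psi_0(L')=x$. Also $Q_0^R$ is the law of $\psi_0$ under $\nu_R$.

Consider the restriction of $Q_x^{L'}$ to $(0,L]$. It has a positive density with respect to the corresponding restriction of $\mu_{L'}$. This density is continuous in $x$, as one sees by writing the path on $[L,L']$ as a Brownian bridge. By Scheff\'e's lemma, the restriction depends continuously on $x$ in total variation. It is therefore enough to prove that the law of $\psi_0(L')$ under $\nu_R$ converges weakly as $R\to\infty$. The limiting restrictions are then mixtures of those of the $Q_x^{L'}$. They are consistent in $L$, and they define $\nu_\infty$.

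The law of $\psi_0(L')$ is even, so its characteristic function is
\[
c_R(\xi)=\int\cos(\xi\psi_0(L'))\dd\nu_R.
\]
Lemma \ref{ginibre}, comparing \eqref{cos} with $\rho=0$, gives
\begin{equation}\label{dom}
c_R(\xi)\geq\exp\Big(-\frac{\theta\xi^2(L')^{2-d}}{2(d-2)}\Big).
\end{equation}
Now let $L'<R<R'$. By the same lemma, $c_{R'}(\xi)$ does not decrease when $\nu_{R'}$ is given the additional weight $\exp(2M\epsilon^{-2}(\cos(\epsilon\psi_0(R))-1))$. As $\epsilon\to0$ this weight becomes $\exp(-M\psi_0(R)^2)$. As $M\to\infty$ the law of $\psi_0(R)$ then concentrates at $0$, so the expectation of $\cos(\xi\psi_0(L'))$ tends to its value under $Q_0^R$. Hence $c_{R'}(\xi)\leq c_R(\xi)$.

Thus $c_R$ converges pointwise, and the limit is continuous at $0$ by \eqref{dom}. L\'evy's continuity theorem finishes the proof.
\end{proof}

\section{Averaging along the random linear wave}\label{avg}

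We return to the ball $B_1$ and the variable $u$. Fix $s$ as in Theorem \ref{main}. We can then fix $b$, $\delta>0$ and $\beta<\frac12$, in this order, so that
\begin{equation}\label{par}
\begin{gathered}
\frac{d}{2s}<b<d-1,\qquad 3\delta\leq\min\Big(bs-\frac d2,\ \frac{d-1-b}{2},\ b-1\Big),\\
(2+\delta)\beta>1.
\end{gathered}
\end{equation}
For $0<r<1$ let $\ell=r^b$. For a real function $u\in L^2_{\mathrm{loc}}(\R)$ define
\begin{gather*}
A_{r,t_0}[u]=\frac1r\int_{t_0}^{t_0+r}\bigg|\frac1\ell\int_t^{t+\ell}\exp\big(2\ii r^{-a}u(t')\big)\dd t'\bigg|\dd t,\\
\Psi_{r,T}[u]=\sup_{|t_0|\leq T}A_{r,t_0}[u].
\end{gather*}
Both quantities lie in $[0,1]$. The first lemma says that they control the averages we need, and that they are insensitive to $H^s$ perturbations.

\begin{lemma}\label{stab}
(1) If $J\subset[-T,T]$ is an interval with $|J|\leq r$, then
\[
\frac1r\bigg|\int_J\exp(2\ii r^{-a}u)\dd t\bigg|\leq\Psi_{r,T}[u]+r^{3\delta}.
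\]
(2) If $|t_0|\leq T$, $y$ is real, and $\eta\in\mathcal{C}_c^\infty(\R)$ is real and equals $1$ on $[-T-2,T+2]$, then
\[
|A_{r,t_0}[u+y]-A_{r,t_0}[u]|\lesssim r^{3\delta}\|\eta y\|_{H^s(\R)}.
\]
\end{lemma}

\begin{proof}
Replace the integrand in (1) by its average over $[t,t+\ell]$. This changes the integral by at most $\ell$, and $\ell\leq r^{1+3\delta}$.

In (2) we may replace $y$ by $\eta y$. The modulus of the inner average is unchanged if $y(t')$ is replaced by $y(t')-y(t)$. So the difference is at most
\[
\frac{2r^{-a}}{r\ell}\int_0^\ell\int_{t_0}^{t_0+r}|y(t+h)-y(t)|\dd t\dd h
\lesssim r^{-a-\frac12}\ell^s\|y\|_{H^s}.
\]
Since $a+\frac12=\frac d2$, the claim follows from \eqref{par}.
\end{proof}

We now define the set of good data:
\begin{equation}\label{sigma}
\Sigma=\bigg\{f\in\cH^0:\int_0^1r^{-1-\delta}\,\Psi_{r,T}[z_f(\cdot,r)]\dd r<\infty\text{ for all }T>0\bigg\}.
\end{equation}

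\begin{proposition}\label{good}
The set $\Sigma$ is Borel. It is invariant under $S(t)$, under time reversal, and under the addition of elements of $\cH^s$. For every $\theta>0$ we have $\mu(\Sigma)=1$.
\end{proposition}

\begin{proof}
By \eqref{l1} with $\sigma=0$, the integrand in \eqref{sigma} is continuous in $(f,r)$. It suffices to use integer $T$, so $\Sigma$ is Borel. Translating or reversing time only changes the value of $T$. The relation $\Sigma+\cH^s=\Sigma$ follows from Lemma \ref{stab}(2) and \eqref{l1}.

Let $z=z_{f(\omega)}$. The last claim will follow from Fubini's theorem once we show that
\begin{equation}\label{mean}
\E\,\Psi_{r,T}[z(\cdot,r)]\lesssim_Tr^{2\delta}.
\end{equation}
We may assume that $r$ is small. From \eqref{data}, for $0<h\leq\ell$,
\[
\E|z(t+h,r)-z(t,r)|^2=2\theta\sum_n\frac{1-\cos(\lambda_nh)}{\lambda_n^2}\,e_n(r)^2.
\]
Keep only the terms $K\leq n<2K$, where $K=\lfloor(4h)^{-1}\rfloor$. For these terms $1-\cos(\lambda_nh)\gtrsim1$. Also $Kr\gtrsim r^{1-b}$ is large, so \eqref{lower} applies. The variance is therefore at least $ch$. As the increments are Gaussian and $2a=d-1$, we obtain
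\begin{align*}
\E\bigg|\frac1\ell\int_t^{t+\ell}e^{2\ii r^{-a}z(t',r)}\dd t'\bigg|^2
&\leq\frac1{\ell^2}\int_0^\ell\int_0^\ell e^{-2cr^{1-d}|t'-t''|}\dd t'\dd t''\\
&\lesssim r^{d-1-b}\leq r^{6\delta}.
\end{align*}
Hence $\E A_{r,t_0}[z(\cdot,r)]\lesssim r^{3\delta}$ for every $t_0$.

To take the supremum in $t_0$ we use Gaussian concentration (see \cite{Bg98}, Chapter 4). It states that a bounded measurable function $G$ of a sequence of independent standard Gaussians, which is $L$-Lipschitz under shifts by elements of $\ell^2$, satisfies $\E e^{x(G-\E G)}\leq e^{x^2L^2/2}$ for real $x$. For $n$ such functions this gives
\[
\E\max_jG_j\leq\max_j\E G_j+L\sqrt{2\log n}.
\]
A shift of $(g_n,h_n)$ by an element of $\ell^2$ changes $f(\omega)$ by an element of $\cH^1\subset\cH^s$ of comparable norm. So by Lemma \ref{stab}(2) and \eqref{l1}, the functions $A_{r,t_0}[z(\cdot,r)]$ with $|t_0|\leq T+1$ have $L\lesssim_Tr^{3\delta}$. Finally $\Psi_{r,T}$ is at most twice the maximum of $A_{r,t_0}$ over the $O_T(r^{-1})$ points $t_0\in r\mathbb{Z}$ with $|t_0|\leq T+1$. This proves \eqref{mean}.
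\end{proof}

The next lemma turns small averages into a small operator norm. For $V\in L^\infty(\R)$, let
\[
[V]_r=\sup_{|J|\leq r}\frac1r\bigg|\int_JV\dd t\bigg|,
\]
where $J$ ranges over intervals.

\begin{lemma}\label{mult}
If $|V|\leq\kappa$, then
\[
\|Vh\|_{r,-}\lesssim\min\big(\Lambda^{-2\beta},\,r^{2\beta}[V]_r^\beta\big)\|h\|_{r,+},
\]
with a constant independent of $r$ and $\Lambda$.
\end{lemma}

\begin{proof}
The first bound holds because $m\geq\Lambda^\beta$. For the second, let
\[
U(t)=\frac1r\int_0^\infty e^{-t'/r}V(t-t')\dd t',
\]
so that $V=U+rU'$. The integral of $V$ over an interval of length $t'$ is at most $(t'+r)[V]_r$ in modulus. An integration by parts thus gives $|U|\leq2[V]_r$. Consequently
\[
\bigg|\int Vhg\dd t\bigg|=\bigg|\int U\big(hg-r(hg)'\big)\dd t\bigg|
\lesssim[V]_r\|\langle r\tau\rangle\widehat h\|_{L^2}\|\langle r\tau\rangle\widehat g\|_{L^2}.
\]
The same integral is bounded by $\kappa\|h\|_{L^2}\|g\|_{L^2}$. Bilinear complex interpolation gives
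\[
\bigg|\int Vhg\dd t\bigg|\lesssim[V]_r^\beta\|\langle r\tau\rangle^\beta\widehat h\|_{L^2}\|\langle r\tau\rangle^\beta\widehat g\|_{L^2}.
\]
Since $\langle r\tau\rangle^\beta\leq r^\beta m(\tau,r)$, the lemma follows by duality.
\end{proof}

\section{Global well-posedness on the ball}\label{wp}

\subsection{Uniqueness and stability}

We allow the nonlinearity to be switched off outside a region $\Omega$. This will be needed for the light cones of Section \ref{whole}.

\begin{proposition}\label{uniq}
Let $\Omega\subset[0,T]\times(0,1)$ be a measurable set such that $\{t:(t,r)\in\Omega\}$ is an interval, possibly empty, for each $r$. Let $f\in\Sigma$ and $\|\phi_j\|_{\cH^s}\leq M$ for $j=1,2$. Suppose that measurable functions $u_j$ satisfy
\[
u_j=z_{f+\phi_j}-D\big(\one_\Omega\cN(u_j)\big)\qquad\text{on }[0,T]\times(0,1),
\]
and put $\mathbf{u}_j=S(t)(f+\phi_j)-\mathbf{D}(\one_\Omega\cN(u_j))$. Then
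\[
\sup_{0\leq t\leq T}\|\mathbf{u}_1(t)-\mathbf{u}_2(t)\|_{\cH^{1/2}}\leq C(f,T,M)\|\phi_1-\phi_2\|_{\cH^{1/2}}.
\]
\end{proposition}

\begin{proof}
Define $y_j=z_{\phi_j}-D(\one_\Omega\cN(u_j))$ for all $t\in\R$, so that $u_j=z_f+y_j$ on $[0,T]$. Take $\eta$ as in Lemma \ref{stab}. By \eqref{l1} and \eqref{l5},
\begin{equation}\label{apriori}
\sup_r\|\eta y_j(\cdot,r)\|_{H^s}\lesssim_{T,M}1.
\end{equation}
Let $F=\one_\Omega(\cN(u_1)-\cN(u_2))$. By the fundamental theorem of calculus, $F=r^{-2}V\cdot(u_1-u_2)$, where
\[
V=\kappa\one_\Omega\int_0^1\cos\Big(2r^{-a}\big(z_f+\gamma y_1+(1-\gamma)y_2\big)\Big)\dd\gamma.
\]
The intersection of an interval with a section of $\Omega$ is an interval. So both parts of Lemma \ref{stab}, together with \eqref{apriori}, give
\[
[V(\cdot,r)]_r\leq\varpi(r):=C_{T,M}\big(\Psi_{r,T}[z_f(\cdot,r)]+r^{3\delta}\big).
\]
Since $f\in\Sigma$, the integral $\int_0^1r^{-1-\delta}\varpi\dd r$ is finite. By H\"older's inequality and the last condition in \eqref{par},
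\[
\int_0^1r^{2\beta-2}\varpi^\beta\dd r\leq\bigg(\int_0^1r^{-\delta}\varpi\,\frac{\mathrm{d}r}{r}\bigg)^\beta\bigg(\int_0^1r^{\frac{(2+\delta)\beta-1}{1-\beta}}\,\frac{\mathrm{d}r}{r}\bigg)^{1-\beta}<\infty.
\]
Dominated convergence now shows that
\[
\epsilon(\Lambda):=\int_0^1r^{-2}\min\big(\Lambda^{-2\beta},r^{2\beta}\varpi(r)^\beta\big)\dd r\longrightarrow0\qquad(\Lambda\to\infty).
\]

Put $w=\one_{[0,T]}z_{\phi_1-\phi_2}-DF$. This function equals $u_1-u_2$ on $[0,T]$, and $V$ vanishes at other times, so $F=r^{-2}Vw$ on $\R\times(0,1)$. Since $|F|\leq2\kappa r^{-1}\one_{[0,T]}$, the norm $\|F\|_\cY$ is finite by \eqref{triv}. We apply Lemma \ref{mult} for each $r$, and then \eqref{l2} and \eqref{l4}, to obtain
\[
\|F\|_\cY\leq C\epsilon(\Lambda)\|w\|_\cX\leq C_{T,\Lambda}\,\epsilon(\Lambda)\|\phi_1-\phi_2\|_{\cH^\beta}+C'\epsilon(\Lambda)\|F\|_\cY.
\]
Here $C'$ does not depend on $\Lambda$. Choose $\Lambda=\Lambda(f,T,M)$ with $C'\epsilon(\Lambda)\leq\frac12$. Then $\|F\|_\cY\leq C(f,T,M)\|\phi_1-\phi_2\|_{\cH^\beta}$. Finally
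\[
\mathbf{u}_1-\mathbf{u}_2=S(t)(\phi_1-\phi_2)-\mathbf{D}F,
\]
and the result follows from \eqref{l3}, because $\beta<\frac12<1-\beta$.
\end{proof}

\subsection{Finite dimensional approximation}

Consider the truncated equation
\begin{equation}\label{trunc}
\partial_t^2u+\mathbf{H}u+\Pi_K\cN(\Pi_Ku)=0.
\end{equation}
The modes $n>K$ evolve linearly. The first $K$ modes solve the Hamiltonian system with energy
\begin{equation}\label{ham}
\frac12\sum_{n\leq K}(\lambda_n^2x_n^2+p_n^2)+\mathcal{V}(\Pi_Kf).
\end{equation}
Each $r^{-a}e_n$ is bounded, so the last term is a smooth function of $(x_n)_{n\leq K}$ with bounded derivatives. Hence \eqref{trunc} has a continuous global flow $\Phi_t^K$ on $\cH^0$.

\begin{proposition}\label{exist}
Every $f\in\cH^0$ has a global solution of \eqref{eq}. If $f\in\Sigma$, this solution is unique, and $\Phi_t^Kf-\mathbf{u}(t)\to0$ in $\mathcal{C}([-T,T],\cH^\sigma)$ for all $T>0$ and $\sigma<1$.
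\end{proposition}

\begin{proof}
Let $u_K$ be the first component of $\Phi_t^Kf$. Then
\[
\Phi_t^Kf-S(t)f=-\Pi_K\mathbf{D}\cN(\Pi_Ku_K).
\]
By Corollary \ref{smooth}, any subsequence has a further subsequence along which the right side converges in $\mathcal{C}([-T,T],\cH^\sigma)$ for all $T$ and all $\sigma<1$. Along it, $\Pi_Ku_K$ converges in $L^2([-T,T]\times(0,1))$ to a function $u$. After one more extraction it converges almost everywhere. The last part of Corollary \ref{smooth} shows that $u=z_f-D\cN(u)$.

If $f\in\Sigma$, Proposition \ref{uniq} with $\Omega=[0,T]\times(0,1)$ and its time reversal show that there is only one solution. So the whole sequence converges.
\end{proof}

We can now prove parts (1) and (2) of Theorem \ref{main}. The set $\Sigma$ has the stated properties by Proposition \ref{good}. Part (1) follows from Propositions \ref{uniq} and \ref{exist} and Corollary \ref{smooth}. Since $\Phi_tf\in S(t)f+\cH^s$, we have $\Phi_t\Sigma\subset\Sigma$, and the group law follows from uniqueness. The map $\Phi_t$ is Borel as a pointwise limit of continuous maps. The Lipschitz bound is Proposition \ref{uniq}.

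\section{Passing to the whole space}\label{whole}

Let $\Sigma_R$ and $\Phi_t^{(R)}$ be the dilations of $\Sigma$ and $\Phi_t$ to the ball $B_R$. Theorem \ref{main} is stated for all temperatures, so $\mu_R(\Sigma_R)=1$.

\begin{proposition}\label{cone}
Let $L<R$ and $f\in\Sigma_R$. There is exactly one solution of \eqref{wm} in the cone $\{|t|+|x|<L\}$ with datum $f|_{B_L}$, namely the restriction of the solution on $B_R$.
\end{proposition}

\begin{proof}
Only uniqueness needs a proof. We may assume $R=1$ and consider $t\geq0$. Let $\psi$ be a solution in the cone, and set
\[
\Omega=\{t\geq0,\ t+r<L\},\qquad\widetilde u=z_f-D\big(\one_\Omega\cN(r^a\psi)\big).
\]
In this half of the cone, $r^{-a}\widetilde u$ and $\psi$ solve the same inhomogeneous linear wave equation with the same Cauchy data. By finite speed of propagation for distributions, they agree there. Hence $\widetilde u=z_f-D(\one_\Omega\cN(\widetilde u))$. By Proposition \ref{uniq}, this equation has at most one solution.
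\end{proof}

Let $\Sigma_\infty$ be the set of radial data $f$ on $\R^d$ with the following property: for every $L$, there are $R>L$ and $f_R\in\Sigma_R$ such that $f=f_R$ on $B_L$.

By Proposition \ref{cone}, such an $f$ has exactly one solution in each cone. It therefore has exactly one solution on $\R^{1+d}$. At time $t$ this solution agrees on $B_{L-|t|}$ with $\Phi_t^{(R)}f_R\in\Sigma_R$. So it stays in $\Sigma_\infty$, and by uniqueness we obtain a flow $\Phi_t^{(\infty)}$ on $\Sigma_\infty$.

Let $\phi\in H^1_{\mathrm{loc}}\times L^2_{\mathrm{loc}}$ be radial, and let $\chi\in\mathcal{C}_c^\infty(B_R)$ be radial and equal to $1$ on $B_L$. Then $\chi\phi$ has finite energy, so $f_R+\chi\phi\in\Sigma_R$. Thus $\Sigma_\infty$ is stable under the addition of $\phi$.

Finally, for each integer $L$ choose a countable union of compact subsets of $\Sigma_{2L}$ which has full $\mu_{2L}$ measure. Its image under restriction to $B_L$ is again a countable union of compact sets. By Proposition \ref{limit}, this image has full measure for the restriction of $\nu_\infty$. Taking the intersection over $L$, we see that $\Sigma_\infty$ contains a measurable set of $\nu_\infty$ measure one.

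\section{Invariance of the Gibbs measures}\label{inv}

\begin{proposition}\label{invball}
The flow $\Phi_t$ preserves $\nu$.
\end{proposition}

\begin{proof}
Let $\dd\nu^K=Z_K^{-1}e^{-\mathcal{V}(\Pi_Kf)/\theta}\dd\mu$. This is the product of the Gibbs measure of \eqref{ham} and a Gaussian measure on the modes $n>K$. The flow $\Phi_t^K$ preserves the first factor by Liouville's theorem and conservation of energy. It preserves the second because it rotates each pair $(\lambda_nx_n,p_n)$. So for every bounded continuous function $G$ on $\cH^0$,
\[
\int G(\Phi_t^Kf)\dd\nu^K=\int G(f)\dd\nu^K.
\]
The densities of the $\nu^K$ are uniformly bounded and converge pointwise to the density of $\nu$. Also $\Phi_t^Kf\to\Phi_tf$ on $\Sigma$, by Proposition \ref{exist}. Dominated convergence gives $\int G\circ\Phi_t\dd\nu=\int G\dd\nu$.
\end{proof}

This completes the proof of Theorem \ref{main}. By dilation, $\Phi_t^{(R)}$ preserves $\nu_R$ for every finite $R$.

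\begin{proposition}
The flow $\Phi_t^{(\infty)}$ preserves $\nu_\infty$.
\end{proposition}

\begin{proof}
Fix $t$ and $\rho>0$, and take $L>\rho+|t|$. By Proposition \ref{cone} there is a map $\Theta$, independent of $R\in(L,\infty]$, such that
\[
(\Phi_t^{(R)}f)|_{B_\rho}=\Theta(f|_{B_L})\qquad\text{for }f\in\Sigma_R.
\]
We check that $\Theta$ is measurable. By Lusin's theorem, $\mu_{2L}$ is carried by countably many compact subsets of $\Sigma_{2L}$ on which $\Phi_t^{(2L)}$ is continuous. Then $\Theta$ is continuous on the image of each of these sets under restriction to $B_L$. By Proposition \ref{limit}, these images carry the restrictions of all the measures $\nu_R$, $L<R\leq\infty$.

For finite $R$, the invariance of $\nu_R$ says that $\Theta$ sends $\nu_R|_{B_L}$ to $\nu_R|_{B_\rho}$. Both measures converge in total variation as $R\to\infty$. Hence $\Theta$ sends $\nu_\infty|_{B_L}$ to $\nu_\infty|_{B_\rho}$. Since $\rho$ is arbitrary, the claim follows.
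\end{proof}

Together with Proposition \ref{limit} and Section \ref{whole}, this proves Theorem \ref{main2}.

\appendix

\section{Behavior at the origin}\label{app}

By \eqref{bm} and Proposition \ref{limit}, almost surely for each of our measures,
\[
\limsup_{r\to0}\psi_0(r)=+\infty,\qquad\liminf_{r\to0}\psi_0(r)=-\infty.
\]
So a typical map wraps around the sphere infinitely often near the origin. In contrast with the exterior problem of \cite{Br22}, it has no topological degree.

Without this oscillation, the uniqueness in Theorem \ref{main2} can fail. We recall a known example (see \cite{SS98}, Chapter 7). Take $d=3$, $\kappa=2$, and the datum $(\frac\pi2,0)$, which belongs to $H^1_{\mathrm{loc}}\times L^2_{\mathrm{loc}}$. The constant $\frac\pi2$ is a solution. Now let
\[
\psi(t,r)=2\arctan(r/t)\quad\text{for }r<t,\qquad\psi(t,r)=\frac\pi2\quad\text{otherwise}.
\]
For $r<t$ one computes
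\[
\partial_t^2\psi-\Delta\psi=\frac{4t(r^2-t^2)}{r(t^2+r^2)^2}=-\frac{\sin2\psi}{r^2}.
\]
The function $r\psi$ is continuous across the characteristic $r=t$, so no singular term arises there. None arises at the vertex either, because $\psi$ is bounded. Thus $\psi$ is a second solution with the same datum. By Theorem \ref{main2}, this ambiguity disappears when almost any sample of $\nu_\infty$ is added to the datum.

\begin{thebibliography}{OTTW26}

\bibitem[BHR24]{BHR} F. Bechtold, F. Harang, N. Rana, \emph{Non-linear Young equations in the plane and pathwise regularization by noise for the stochastic wave equation}, Stoch. Partial Differ. Equ. Anal. Comput. 12 (2024).

\bibitem[Bg98]{Bg98} V. Bogachev, \emph{Gaussian measures}, Amer. Math. Soc., 1998.

\bibitem[Bo94]{Bo94} J. Bourgain, \emph{Periodic nonlinear Schr\"odinger equation and invariant measures}, Comm. Math. Phys. 166 (1994).

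\bibitem[Bo96]{Bo96} J. Bourgain, \emph{Invariant measures for the 2D-defocusing nonlinear Schr\"odinger equation}, Comm. Math. Phys. 176 (1996).

\bibitem[BB14]{BB14} J. Bourgain, A. Bulut, \emph{Invariant Gibbs measure evolution for the radial nonlinear wave equation on the 3d ball}, J. Funct. Anal. 266 (2014).

\bibitem[Br22]{Br22} B. Bringmann, \emph{On Gibbs measures and topological solitons of exterior equivariant wave maps}, arXiv:2210.00537.

\bibitem[Br23]{Br23} B. Bringmann, \emph{Invariant Gibbs measures for $(1+1)$-dimensional wave maps into Lie groups}, arXiv:2309.06261.

\bibitem[BLS24]{BLS24} B. Bringmann, J. L\"uhrmann, G. Staffilani, \emph{The wave maps equation and Brownian paths}, Comm. Math. Phys. 405 (2024).

\bibitem[BT08]{BT08} N. Burq, N. Tzvetkov, \emph{Random data Cauchy theory for supercritical wave equations II: a global existence result}, Invent. Math. 173 (2008).

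\bibitem[CG16]{CG16} R. Catellier, M. Gubinelli, \emph{Averaging along irregular curves and regularisation of ODEs}, Stochastic Process. Appl. 126 (2016).

\bibitem[CDX16]{CDX16} O. Costin, R. Donninger, X. Xia, \emph{A proof for the mode stability of a self-similar wave map}, Nonlinearity 29 (2016).

\bibitem[Da07]{Da07} A. M. Davie, \emph{Uniqueness of solutions of stochastic differential equations}, Int. Math. Res. Not. (2007).

\bibitem[De12]{De12} Y. Deng, \emph{Two-dimensional nonlinear Schr\"odinger equation with random radial data}, Anal. PDE 5 (2012).

\bibitem[Do11]{Do11} R. Donninger, \emph{On stable self-similar blowup for equivariant wave maps}, Comm. Pure Appl. Math. 64 (2011).

\bibitem[FP78]{FP78} J. Fr\"ohlich, Y. M. Park, \emph{Correlation inequalities and the thermodynamic limit for classical and quantum continuous systems}, Comm. Math. Phys. 59 (1978).

\bibitem[Gi70]{Gi70} J. Ginibre, \emph{General formulation of Griffiths' inequalities}, Comm. Math. Phys. 16 (1970).

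\bibitem[Ka66]{Ka66} T. Kato, \emph{Wave operators and similarity for some non-selfadjoint operators}, Math. Ann. 162 (1966).

\bibitem[LRS88]{LRS88} J. Lebowitz, H. Rose, E. Speer, \emph{Statistical mechanics of the nonlinear Schr\"odinger equation}, J. Statist. Phys. 50 (1988).

\bibitem[OTTW26]{OTTW26} T. Oh, L. Tolomeo, N. Tzvetkov, Y. Wang, \emph{Radial $\Phi^4$ models in supercritical regimes}, arXiv:2610.31267.

\bibitem[Sh88]{Sh88} J. Shatah, \emph{Weak solutions and development of singularities of the $SU(2)$ $\sigma$-model}, Comm. Pure Appl. Math. 41 (1988).

\bibitem[SS98]{SS98} J. Shatah, M. Struwe, \emph{Geometric wave equations}, Courant Lecture Notes 2, 1998.

\bibitem[St67]{St67} R. Strichartz, \emph{Multipliers on fractional Sobolev spaces}, J. Math. Mech. 16 (1967).

\bibitem[Wa44]{Wa44} G. N. Watson, \emph{A treatise on the theory of Bessel functions}, 2nd ed., Cambridge University Press, 1944.

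\bibitem[Xu14]{Xu14} S. Xu, \emph{Invariant Gibbs measure for 3D NLW in infinite volume}, arXiv:1405.3856.

\end{thebibliography}

\end{document}
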